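\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PD}{PD}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\En}{\mathcal E}

\begin{document}
\title[The Poisson--Dirichlet law on the lattice]{The Poisson--Dirichlet law
for the quantum Heisenberg ferromagnet and the interchange process in
dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interchange process on the $d$-dimensional torus, $d\ge3$, with a
weight $\theta$ for each cycle. For every $\theta>0$ and every sufficiently
large fixed time, most vertices lie in macroscopic cycles, and the lengths of
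these cycles follow the Poisson--Dirichlet law with parameter $\theta$. The
case $\theta=2$ gives long-range order for the quantum Heisenberg ferromagnet
in all dimensions $d\ge3$. The case $\theta=1$ gives infinite cycles on $\ZZ^3$
and $\ZZ^4$.
\end{abstract}
\maketitle

\section{Introduction}

At low temperature the spins of a ferromagnet should line up. For the
spin-$\frac12$ quantum Heisenberg ferromagnet this is a statement about random
permutations. By work of Powers \cite{Pw}, Conlon and Solovej \cite{CS} and
T\'oth \cite{T}, the model is equivalent to the interchange process with a
weight $2$ for every cycle, and magnetic order corresponds to long cycles.

The complete graph is well understood. Schramm \cite{S} proved that without
weights the long cycles have Poisson--Dirichlet lengths. With weight $2$, Alon
and Kozma \cite{AK} found a closed formula for the magnetisation, from which
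they recovered its jump from order $\sqrt n$ to order $n$. Bj\"ornberg,
Fr\"ohlich and Ueltschi \cite{BFU} computed, for integer weights, a family of
expectations which agree with the Poisson--Dirichlet law. Long cycles are also
known on trees \cite{A,H}, on the Hamming graph \cite{AKM} and on random
regular graphs \cite{Po}.

On the lattice, in dimension $d\ge3$ and at large times, three things have been
conjectured. The magnetisation should be of the order of the volume (this is
part of the conjecture stated in \cite{AK}). The unweighted process should have
infinite cycles \cite{T}. The long cycles should have Poisson--Dirichlet
lengths, as proposed by Goldschmidt, Ueltschi and Windridge \cite{GUW}.

Elboim and Sly \cite{ES} proved the second statement for $d\ge5$. Recently,
OpenAI \cite{O1} constructed magnetised infinite-volume states of the
ferromagnet for all $d\ge3$, and in \cite{O2} proved the first statement,
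together with the limit law of the magnetisation, for three-dimensional tori of
even side. These two papers treat all spins. They use stable polynomials in a
way that is tied to the weight $2$, and they do not determine the law of the
cycle lengths. Here we prove all three statements for all $d\ge3$, and the
third for every positive weight.

\subsection{The weighted interchange process}

Let $V=(\ZZ/l\ZZ)^d$ and $n=l^d$. Every edge rings at rate $1$, and $\pi$ is
the ordered product of the transpositions that ring before time $t$. Let
$\alpha_k$ be the number of cycles of $\pi$ of length $k$, let
$\alpha=\sum\alpha_k$, and let $\lambda_1\ge\lambda_2\ge\dotsb$ be the cycle
lengths. We write $\PP$ for the law with density proportional to
$\theta^\alpha$. The parameters $d$, $\theta$ and $t$ stay fixed as
$l\to\infty$.

\begin{thm}\label{thm:long}
Let $d\ge3$, $\theta>0$ and $\varepsilon>0$. For all
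$t\ge t_0(d,\theta,\varepsilon)$,
\[
\lim_{\xi\to0}\liminf_{l\to\infty}
\PP\Big(\sum_{k>\xi n}k\alpha_k\ge(1-\varepsilon)n\Big)=1.
\]
\end{thm}

Recall that $\PD(\theta)$ is the law of the ranked pieces of a unit stick from
which one repeatedly breaks off an independent $\mathrm{Beta}(1,\theta)$
fraction of what remains. Let $N$ be the number of vertices in cycles longer
than $\sqrt n$.

\begin{thm}\label{thm:PD}
Let $d\ge3$ and $\theta>0$. For all $t\ge t_1(d,\theta)$ the following hold.
\begin{enumerate}
\item Cycles of intermediate length carry no mass:
\[
\lim_{\ell\to\infty,\ \xi\to0}\ \limsup_{l\to\infty}\
\frac1n\EE\sum_{\ell<k\le\xi n}k\alpha_k=0.
\]
\item The sequence $(\lambda_1/N,\lambda_2/N,\dotsc)$ converges in law to
$\PD(\theta)$, and is asymptotically independent of $N/n$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:one}
Let $d\ge3$, $\theta=1$ and $t$ be large. The interchange process on $\ZZ^d$
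almost surely has infinite cycles at time $t$, and the probability $p(t)$ that
the origin lies in one tends to $1$ as $t\to\infty$. On the torus,
$(\lambda_i/(p(t)n))_{i\ge1}$ converges in law to $\PD(1)$.
\end{cor}

\subsection{The quantum model}

The Hamiltonian of the ferromagnet is
$-\frac14\sum_{x\sim y}\boldsymbol\sigma_x\cdot\boldsymbol\sigma_y$, where
$\boldsymbol\sigma_x$ is the vector of Pauli matrices at $x$. Let $m^2(t)$ be
the Gibbs expectation of $(\sum_x\sigma^z_x)^2$ at inverse temperature $2t$.
Then $m^2(t)=\EE\sum k^2\alpha_k$ with $\theta=2$, see \cite{T,AK}.

\begin{cor}\label{cor:two}
For $d\ge3$ and large $t$ we have $m^2(t)=\frac13\EE N^2+o(n^2)$. In particular
$m(t)\gtrsim n$, and $\liminf_l m^2(t)/n^2\to\frac13$ as $t\to\infty$.
\end{cor}

The conjecture in \cite{AK} also asks for a single critical time, with
$m(t)\lesssim\sqrt n$ at all smaller times and $m(t)\gtrsim n$ at all larger
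ones. We do not prove this, as our method says nothing about intermediate
times. Nor do we prove that $N/n$ converges to a constant when $\theta\ne1$.

\subsection{Pins and random walks}

Our starting point is taken from \cite{O1}. Fix some points of space-time,
called pins, and reveal the cycles that miss them. A determinant identity shows
that the next pin on any remaining trajectory is distributed as for a Markov
chain which avoids the revealed cycles. The idea of testing the resulting
environment on sparse sets of points is also from \cite{O1}.

One must then show that the revealed cycles do not form walls that trap the
chain. For $\theta=2$ this follows in \cite{O1} from a negative correlation
inequality. We have no such inequality, and argue as follows.

First, every union of cycles looks locally like an independent selection of
trajectories, outside a set too small to contain a wall (\S\ref{sec:cells}).
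This is in the spirit of the superexponential estimate of \cite{KOV}. So on the
outer face of any wall there are places where the obstacles have a definite
density but the chain still mixes. We pin obstacles at a tree-like set of such
places, as in the renormalisation schemes of \cite{Sz,R}, and reveal their
trajectories one at a time. The determinant identity applies afresh at each
step, and shows that the wall is very unlikely (\S\ref{sec:spread}). An ordered
region therefore spreads from a bounded seed to the whole torus.

For theorem \ref{thm:PD} we show that two long arcs touch in proportion to the
product of their lengths. This makes the split-merge heuristic of \cite{GUW}
rigorous.

\subsection{Recap of notation}

Put a Poisson process of rate $2$ on each edge during $[0,t)$. Its points are
\emph{nodes}. Each node is independently a \emph{crossing} with probability
$\frac12$, and $\pi$ is the product of the crossings. A \emph{forward path}
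moves forward in time and may, but need not, change vertex at each node it
meets. The \emph{line} $x$ is the forward path from $(x,0)$ to $(\pi(x),t)$
which changes vertex exactly at the crossings. We identify vertices with their
lines. When time $t$ is glued to time $0$, cycles become \emph{loops}. An
\emph{arc} is a set $\{x,\pi(x),\dotsc,\pi^k(x)\}$. Distances are in the sup
norm.

For a finite set $P$ of space-time points, the \emph{pins}, let $U(P)$ be the
union of the loops that miss $P$. Let $\PP^P$ be the measure in which only these
loops have weight $\theta$. The pins cut the other loops into \emph{strands}.
With $\Theta=\max(\theta,1/\theta)$, for $P\subset P'$ we have
\begin{equation}\label{eq:change}
\Theta^{-|P'\setminus P|}\,\PP^{P'}\le\PP^P\le\Theta^{|P'\setminus P|}\,\PP^{P'}.
\end{equation}
Inserting a node changes the weight by a factor between $\Theta^{-1}$ and
$\Theta$. By the Mecke formula, the factorial moment measures of the nodes are
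at most those of a Poisson process of rate $2\Theta$. Hence
\begin{equation}\label{eq:speed}
\PP^P(\text{a forward path from a given point meets $k$ nodes in time $s$})
\le(Cs/k)^k,
\end{equation}
and these bounds multiply over disjoint regions.

We choose constants in the following order: $\delta$ small and $Q$ large,
depending on $d$; then $J$ large; $\delta_0=1/(10J)$; and $\eta$ small, with
$(2\eta)^{1/4}\le\delta_0/8$ and $3\eta\le\varepsilon$. Finally $\rho$ is a
sufficiently large power of $Q$, and
\[
r=\rho^{100d},\qquad j=\lceil\log^2r\rceil,\qquad w=j^{2d},\qquad t\ge3r.
\]
Until \S\ref{sec:equi}, $C$ and $c$ do not depend on $r$, $t$ or $l$. ``With
high probability'' refers to $l\to\infty$.

\section{The next pin}\label{sec:pin}

Fix the positions of the nodes and a set $P$ of pins. They cut space-time into
\emph{segments}. We write $x^-$ and $x^+$ for the segments just before and just
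after a point $x$. Reveal $U(P)$, and then some strands, each chosen on the
basis of what has been seen. The other segments are \emph{hidden}. A node is
\emph{free} if its four segments are hidden.

Under $\PP^P$ the weight is now known. So the states of the free nodes are
uniform among the \emph{completions}, meaning the assignments in which no hidden
loop misses $P$.

Let $u$ be a function on the hidden segments. The \emph{energy} of a node or pin
is the squared oscillation of $u$ over the hidden segments touching it. We write
$\En(u)$ for the total energy. The first assertion below is a version of the
formula in \cite[\S4]{O1}; see \cite{AK13} for an earlier determinantal formula
for this process.

\begin{lem}\label{lem:pin}
Let $Y\subset P$, and let $u(e)$ be the conditional probability that the strand
containing the hidden segment $e$ ends in $Y$. At a free node, the value of $u$
on each incoming segment is the average of its values on the two outgoing ones.
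Moreover
\[
\sum_{x\in P:\ x^+\text{ hidden}}u(x^+)\le|Y|,\qquad\En(u)\le3|Y|.
\]
The same holds with time reversed.
\end{lem}

\begin{proof}
Give the free nodes independent fair states. For hidden segments $e,f$, let
$T(e,f)=1$ if the line through $e$ passes to $f$ at a node, and $T(e,f)=0$
otherwise. Then $I-T$ is block diagonal. It has a singular block for each hidden
loop missing $P$, and a block of determinant $1$ for each strand. So $\det(I-T)$
is the indicator of being a completion. For $y\in P$, the $(e,y^-)$ entry of the
adjugate is the indicator of being a completion in which $e$ leads to $y$.

Changing one node changes $T$ by a fixed matrix of rank one. Hence every minor
of $I-T$ is affine in the variable of each node, and its mean is the
corresponding minor of $I-\overline T$, where $\overline T$ is the mean of $T$.
By Cramer's rule $u=(I-\overline T)^{-1}\mathbf 1_{\{y^-:y\in Y\}}$, which
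gives the first assertion.

Every hidden segment has one beginning and one end. Summing ``outgoing minus
incoming'' over all nodes and pins, first for $u$ and then for $u^2$, gives
\[
\sum u(x^+)=\sum u(x^-),\qquad
\tfrac12(\text{energy of the nodes})+\sum u(x^+)^2=\sum u(x^-)^2.
\]
Both right-hand sides are at most $|Y|$. The energy of a pin $x$ is at most
$u(x^+)^2+u(x^-)^2$, and the bounds follow.
\end{proof}

In \S\ref{sec:cells} and \S\ref{sec:spread} probabilities refer to $\PP^{P_0}$,
for an arbitrary set $P_0$ of pins at time $0$. We also allow conditioning on
the entire configuration on any set of edges at distance at least $r^2$ from
the boxes under discussion. A conditioned node is treated as two separate
points, one on each line. Then \eqref{eq:change}, lemma \ref{lem:pin} and,
where we use it, \eqref{eq:speed} are unaffected.

\section{The cells}\label{sec:cells}

Define $g$ and $H$ by $r=\rho Q^g$ and $rQ^H\le l<rQ^{H+1}$. Divide each side of
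the torus into $Q^{g+H}$ intervals whose lengths differ by at most one, and so
lie in $[\rho,Q\rho]$. Divide the time interval $[r,2r)$ into $Q^g$ intervals of
length $\rho$. Products of these intervals are \emph{cells}. Grouping $Q^g$
consecutive intervals in each direction gives \emph{cubes}.

The \emph{base} of a cell or cube is its projection to $V$. The \emph{test
points} of a cell are its points at its initial time. The \emph{density} of a
set of lines $U$ in a union of cells is the proportion of test points lying on
$U$. Let $b^+$ be the set of integer space-time points within distance $\rho$ of
the cell $b$.

\begin{defn}\label{def:cell}
Let $U$ be a set of lines. A cell $b$ is \emph{thin} if $U$ has density at most
$\delta$ in $b$. It is \emph{connected} if, for all $(x,s)\in b^+$ and all
$y,y'$ within distance $w$ of $x$:
\begin{enumerate}
\item[(a)] no forward path from $(y,s)$ meets more than $w/10$ nodes by time
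$s+1$;
\item[(b)] at time $s$, some line outside $U$ is within distance $w/10$ of $x$;
\item[(c)] one can go from $(y,s)$ to $(y',s)$ by moving along lines, in either
direction, and changing lines at nodes. The route passes at most $w^{3d}$ nodes,
stays within distance $w^2$ of $x$ and within the times $[s,s+2w]$, and uses no
line of $U$ except those through its two endpoints.
\end{enumerate}
A cell is \emph{atypical} if it is not connected although it, or a cell sharing
a face with it, is thin. A cube is \emph{irregular} if it has more than
$r^{d-1/10}$ atypical cells.
\end{defn}

Thinness and connectedness are preserved when $U$ decreases. The next lemma
fixes $\delta$. It is a percolation estimate, and is proved in the appendix.

\begin{lem}\label{lem:iid}
In the unweighted process on $\ZZ^d$, let $U$ contain each line independently
with probability $p$. For every $p\in[0,1]$, a given cell is atypical with
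probability at most $e^{-cj}$.
\end{lem}

We now transfer this to all sets that are nearly invariant under $\pi$.

\begin{lem}\label{lem:local}
Fix $m$ cubes and $k\ge0$. The probability that there is a set $U$ with
$|U\triangle\pi(U)|\le k$ for which they are all irregular is at most
$(mr^{2d})^ke^{-mj}$.
\end{lem}

\begin{proof}
\emph{Step 1: reductions.} Call a cube \emph{fast} if some forward path,
starting within distance $6rj$ of its base at a time in $\rho\ZZ\cap[0,3r)$,
meets more than $j\rho$ nodes in the next $\rho$ units of time. Select at least
$cm/j^d$ of the cubes with bases $20rj$ apart. By \eqref{eq:speed}, half of them
are fast with probability at most $\frac12e^{-mj}$. We sum over the choice of a
half which is not fast. It then suffices to prove, for $m$ cubes $20rj$ apart,
the bound $(mr^{2d})^k\exp(-cmr^{d-1/5})$ for the event in the lemma intersected
with the event that no cube is fast.

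To a cell $b$ with initial time $s_b$ attach the \emph{region}
$D_b\times[s_b-2\rho,s_b+3\rho]$, where $D_b$ is the $\rho^2$-neighbourhood of
its base. The cells of our cubes split into at most $\rho^{2d}$ classes, with
disjoint regions in each class. Fix a class. We must bound the event
$\mathcal B$ that no cube is fast and, for some $U$ as in the lemma, at least
$mr^{d-1/10}\rho^{-2d}$ cells of the class are atypical.

\emph{Step 2: removing the weight.} Let $O$ be the $5rj$-neighbourhood of the
bases. Tile it by rectangular \emph{tiles} with sides between $r^{1/(2d+5)}$ and
twice that. Call a node \emph{inner} if it lies inside a tile before time
$\sqrt r$, or inside a region of the class. Condition on all other nodes. We may
assume that these alone make no cube fast.

Call the lines obtained by deleting the inner nodes \emph{reference lines}. A
reference line that can meet an inner node starts in the
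$j\sqrt r$-neighbourhood $W$ of $O$. View each inner crossing as a transposition
of two reference lines. The first-return map of $\pi$ to $W$ is then
$\sigma\pi_2\pi_1$, where $\sigma$ is fixed, $\pi_1$ comes from the tiles and
$\pi_2$ from the regions.

Let $\alpha'$ be the number of cycles of this map. Let $\mathbf P,\mathbf E$
refer to the unweighted law of the inner nodes. The variable part of the weight
lies between $\Theta^{-\alpha'}$ and $\Theta^{\alpha'}$. So for an integer
$q\ge\Theta^2$, the Cauchy--Schwarz and Jensen inequalities bound the
conditional probability of $\mathcal B$ by
\begin{equation}\label{eq:CS}
\mathbf E(\Theta^{\alpha'};\mathcal B)\big/\mathbf E\Theta^{-\alpha'}
\le\mathbf P(\mathcal B)^{1/2}\,\mathbf Eq^{\alpha'}.
\end{equation}

Let permutations act on $(\mathbb C^q)^{\otimes W}$. Then
$\mathbf Eq^{\alpha'}=\Tr(\sigma\,\mathbf E\pi_2\,\mathbf E\pi_1)
\le\|\mathbf E\pi_1\|_1$, the trace norm. For a box $D$ let
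$\Delta_D=\sum(1-(xy))$, summed over its edges. Let $\Delta$ be the sum of
$\Delta_D$ over the tiles. Cutting time at the conditioned crossings gives
$\mathbf E\pi_1=\prod e^{-s_i\Delta_i}$, where $\sum s_i=\sqrt r$ and each
$\Delta_i$ is conjugate to $\Delta$ by a permutation. H\"older's inequality for
Schatten norms gives $\|\mathbf E\pi_1\|_1\le\Tr e^{-\sqrt r\Delta}$.

On any graph the interchange process has the same spectral gap as the random
walk \cite{CLR}. So $\Delta_D$ has gap at least $c/(\operatorname{diam}D)^2$.
On $(\mathbb C^q)^{\otimes D}$ its kernel has dimension at most $(|D|+1)^q$.
Each tile therefore contributes a factor of at most
\[
(|D|+1)^q+q^{|D|}\exp\big(-c\sqrt r/(\operatorname{diam}D)^2\big)\le r^C.
\]
There are at most $Cmj^dr^{d-3/11}$ tiles, and
$|W\setminus O|\le Cmj^dr^{d-1/2}$. Hence, for any fixed $q$,
\begin{equation}\label{eq:trace}
\|\mathbf E\pi_1\|_1\le\exp(mr^{d-1/4}).
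\end{equation}

\emph{Step 3: the unweighted estimate.} At most $j\rho|D_b|$ conditioned nodes
touch $D_b$ in the first unit of time of its region. So this unit contains an
interval $I_b$ of length $\kappa=\rho^{-2d-2}$ with none of them. Let $\chi_b$
be the indicator that $b$ is atypical when the positions of $U$ in $D_b$ at the
end of $I_b$ are propagated using only the later nodes inside the region. If no
cube is fast, $\chi_b$ agrees with true atypicality, since nothing reaches the
vicinity of $b$ from the boundary of $D_b$ in the time available.

Given these later nodes, let $p_b$ be the largest mean of $\chi_b$ over a
uniform subset of $D_b$ of prescribed size. The $p_b$ are independent under
$\mathbf P$. A binomial variable with integer mean equals its mean with
probability at least $1/(|D_b|+1)$. So lemma \ref{lem:iid} and \eqref{eq:speed}
give $\mathbf Ep_b\le e^{-cj}$.

Take $q=2$, so that basis vectors are subsets of $W$, and put
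$\gamma=\rho^{-2d-7}$. We claim that
\begin{equation}\label{eq:norm}
\|e^{\gamma\chi_b}e^{-\kappa\Delta_{D_b}}\|\le1+p_b.
\end{equation}
Write a vector as $f_0+f_1$, with $f_0$ in the kernel of $\Delta_{D_b}$ and
$f_1$ orthogonal to it. Its image under $e^{-\kappa\Delta_{D_b}}$ is $f_0+f_2$,
with $f_2\perp f_0$ and $\|f_2\|^2\le(1-6\gamma)\|f_1\|^2$. Also
$\|\chi_bf_0\|^2\le p_b\|f_0\|^2$. Thus
\[
\|e^{\gamma\chi_b}(f_0+f_2)\|^2
\le\|f_0+f_2\|^2+3\gamma\|\chi_b(f_0+f_2)\|^2
\le(1+6\gamma p_b)\|f_0\|^2+(1+6\gamma)\|f_2\|^2,
\]
which proves \eqref{eq:norm}.

If $U$ is as in the lemma, then $F=U\cap W$ satisfies
$\sigma\pi_2\pi_1F=F\triangle Z$ for some $Z$ with $|Z|\le k$. There are at most
$(mr^{2d})^k$ choices of $Z$. Fix one, and consider
\[
\sum_{F\subset W}e^{\gamma\sum_b\chi_b}\,
\mathbf 1\{\sigma\pi_2\pi_1F=F\triangle Z\}.
\]
Average over the nodes in the tiles and in the sets $D_b\times I_b$. The result
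is the trace of a product of $\mathbf E\pi_1$, permutation matrices, and one
operator \eqref{eq:norm} for each cell of the class. So the full expectation is
at most
$\|\mathbf E\pi_1\|_1\prod_b(1+\mathbf Ep_b)\le2^m\exp(mr^{d-1/4})$.

Since $\gamma\rho^{-2d}\ge r^{-1/10}$, Markov's inequality gives
$\mathbf P(\mathcal B)\le(mr^{2d})^k\exp(-\frac12mr^{d-1/5})$. We conclude by
\eqref{eq:CS} and \eqref{eq:trace}.
\end{proof}

\section{The hierarchy of boxes}\label{sec:boxes}

An \emph{$i$-box} is obtained by grouping $Q^i$ consecutive intervals in each
space direction and $Q^{\min(i,g)}$ in time. A $(g+h)$-box has \emph{height}
$h$. Thus cubes have height $0$, and the \emph{layer} $V\times[r,2r)$ has height
$H$. The $i$-boxes in an $(i+1)$-box are its \emph{children}. They form a grid
$\{1,\dotsc,Q\}^D$, where $D=d+1$ if $i<g$ and $D=d$ otherwise. A \emph{row} is
an axis-parallel line of this grid. Boxes of the same level are \emph{adjacent}
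if they share a face.

Fix $U$, and put $a=1/(100(d+1))$ and $\beta=a/(2d+3)$. We assume
$\beta\ge Q^{-1/100}$. A cell is \emph{good} if it is thin and connected. A
larger box is \emph{good} if, in each direction, at most a proportion $a$ of its
rows contain a bad child.

Choose two independent uniform children of a good box, and join them by a
\emph{staircase}, which corrects one coordinate at a time. Each leg lies in a
uniformly distributed row, so the staircase is entirely good with probability at
least $0.99$. Hence one cluster of good children contains $99\%$ of all the
children. We call it the \emph{giant}.

\begin{defn}
Fix a box $B$ and a good child $B'$, and consider only boxes inside $B$. The
children of $B$ in the good cluster of $B'$ are \emph{linked}. If $F$ is linked
and $F'$ is equal or adjacent to $F$, then the members of the cluster of good
children of $F\cup F'$ containing the giant of $F$ are linked. A bad box
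adjacent to a linked one is \emph{exposed}. A test point is \emph{anchored} if
its cell is connected, and is linked or adjacent to a linked cell.
\end{defn}

\begin{lem}\label{lem:exposed}
An exposed box other than a cell has at least $\beta Q^{D-1}$ exposed children.
\end{lem}

\begin{proof}
Let $F'$ be adjacent to the linked box $F$, and let $\Gamma$ be the cluster in
the definition. Let $E$ be the set of bad children of $F'$ adjacent to $\Gamma$,
and suppose $|E|<\beta Q^{D-1}$. We show that $F'$ is good.

At least $98\%$ of the rows of $F$ pointing towards $F'$ lie in $\Gamma$. Each
of them continues in $\Gamma$ across $F'$ unless it meets $E$. So $\Gamma$
contains half of the children of $F'$.

A staircase in $F'$ from $\Gamma$ to its complement meets $E$, and a random
staircase meets $E$ with probability at most $D|E|Q^{1-D}$. So at most $2DQ|E|$
children of $F'$ lie outside $\Gamma$. A row containing a bad child either
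misses $\Gamma$ or meets $E$. In each direction there are thus at most
$(2D+1)|E|\le aQ^{D-1}$ such rows.
\end{proof}

The next lemma is the main place where we use $d\ge3$. From now on every pin is
a test point or lies at time $0$. Let $\En_i(x)$ be the energy of the nodes and
pins within distance $\rho Q^{i+3}$ of $x$.

\begin{lem}\label{lem:flat}
Suppose that all revealed segments lie on $U$, and let $u$ be a function on the
hidden segments. There is a number $\bar u$ such that, for anchored test points
$x$,
\[
|u(x^+)-\bar u|\le L\sum_{i\ge0}20^{-i}\En_i(x)^{1/2}.
\]
One may take $L=w^C$ if $x$ is not on $U$. One may take $L=\rho^{-1/10}$ if $u$
is as in lemma \ref{lem:pin} (with time running forward) and $x^+$ is hidden.
\end{lem}

\begin{proof}
For an integer point $z=(y,s)$, let $\tilde u(z)$ be the value of $u$, just
after time $s$, on the line outside $U$ nearest to $y$. Let $e(z)$ be the energy
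within distance $2w^2$ of $z$. If $b$ is connected and $z,z'\in b^+$ are
neighbours, then (a)--(c) and Cauchy--Schwarz give
$|\tilde u(z)-\tilde u(z')|^2\le w^Ce(z)$.

Let $\bar u(b)$ be the mean of $\tilde u$ on $b$, and let $x$ be a test point of
$b$. The discrete Sobolev--Poincar\'e inequality in dimension $d+1\ge4$ gives
\begin{equation}\label{eq:sob}
\|\tilde u-\bar u(b)\|_{\ell^4(b^+)}\le w^C\En_0(x)^{1/2}.
\end{equation}
If $x$ is not on $U$, this bounds $|u(x^+)-\bar u(b)|$.

If $u$ is as in lemma \ref{lem:pin}, run a walk from $x^+$ along hidden
segments, tossing a fair coin at each free node. Observe it at the next
$\sqrt\rho$ integer times. It meets no pin, so the value of $u$ at its position
has mean $u(x^+)$ at each of these times. By (a) it stays in $b^+$. When it is
at $z$, the line it occupies is hidden for the next $2w$ units of time. So by
(c) its value differs from $\tilde u(z)$ by at most $w^Ce(z)^{1/2}$. The
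observed points are distinct. Averaging over them, with H\"older's inequality
and \eqref{eq:sob}, gives
\[
|u(x^+)-\bar u(b)|\le w^C\rho^{-1/8}\En_0(x)^{1/2}.
\]

It remains to compare $\bar u(b)$ with a constant. For adjacent connected cells,
the Poincar\'e inequality bounds $|\bar u(b)-\bar u(b')|^2$ by $w^C\rho^{1-d}$
times the energy within distance $\rho$ of $b\cup b'$.

For a larger good box $F$, let $\bar u(F)$ be a median of $\bar u$ over its good
children. For a union $R$ of $(i+1)$-boxes, let $\mathcal D_i(R)$ be the sum of
$|\bar u(b)-\bar u(b')|^2$ over adjacent good $i$-boxes in $R$.

Let $F,F'$ be adjacent good $(i+1)$-boxes with $\bar u(F)\ge\bar u(F')$. Join a
uniform child of $F$ to a uniform child of $F'$ by a staircase. With probability
at least $\frac15$ the staircase is good, starts at a value at least
$\bar u(F)$, and ends at a value at most $\bar u(F')$. Its length is at most
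$C_dQ$, and it uses any given adjacent pair with probability at most $Q^{1-D}$.
Hence
\[
|\bar u(F)-\bar u(F')|^2\le C_dQ^{2-D}\mathcal D_i(F\cup F'),
\]
with $C_d$ depending only on $d$. Since $D\ge3$, for large $Q$ we get
$\mathcal D_i(R)\le400^{-i}\mathcal D_0(R)$.

Suppose the $i$-box $b$ is linked through $F$ and $F'$. Its cluster contains
good children of $F$ on both sides of the median, so
$|\bar u(b)-\bar u(F)|^2\le C\mathcal D_i(F\cup F')$. Similarly, a linked child
of $B$ is compared with $B'$ along their cluster. We sum these bounds along the
chain of linked boxes leading from the cell of $x$ to $B'$. This gives
\[
|\bar u(b)-\bar u(B')|\le\rho^{-1/2}\sum_i20^{-i}\En_i(x)^{1/2}
\]
for the cell $b$ of $x$. Take $\bar u=\bar u(B')$.
\end{proof}

Call a set of test points \emph{sparse} if every $i$-box contains at most
$2j\cdot100^i$ of them.

\begin{cor}\label{cor:hit}
Suppose that all revealed segments lie on $U$, and let $u$ be as in lemma
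\ref{lem:pin}. Let $X$ be a sparse set of anchored pins with hidden outgoing
segments. For $\emptyset\ne X'\subset X$,
\[
\min_{x\in X'}u(x^+)\le\frac{|Y|}{|X|}+\rho^{-1/20}\sqrt{\frac{|Y|}{|X'|}}.
\]
\end{cor}

\begin{proof}
Sparseness gives $\sum_{x\in X}\En_i(x)\le Cj100^i\En(u)$. By lemmas
\ref{lem:pin} and \ref{lem:flat},
$\sum_{x\in X}(u(x^+)-\bar u)^2\le Cj\rho^{-1/5}|Y|$. Compare the averages of
$u(x^+)$ over $X'$ and over $X$ with $\bar u$, and recall that the second
average is at most $|Y|/|X|$.
\end{proof}

The function $u$ depends only on the revealed data. So the conclusion holds as
soon as \emph{some} completion of these data satisfies the hypotheses. This is
what allows us to apply it repeatedly.

\section{The spreading of order}\label{sec:spread}

\begin{defn}
A box $b\subsetneq B$ is \emph{clean in $B$} if every box $F$ with
$b\subsetneq F\subset B$ has only good children. The box $B$ is \emph{excellent}
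if, for each $i$ below its level, the proportion of its $i$-boxes that are not
clean is at most $r^{-1/20}/(i+1)$. A child $B'$ \emph{seeds} $B$ if at least a
proportion $1-\delta_0$ of the test points of $B'$ are off $U$ and in cells that
are clean in $B'$.
\end{defn}

These properties are preserved when $U$ decreases. Boxes that are clean in $B$
are linked, for any choice of $B'$. If $B$ is excellent and $U$ has density at
most $\delta_0/4$ in $B$, then $B$ seeds its parent. In that case, by Markov's
inequality,
\begin{equation}\label{eq:half}
\text{at least half of the children of $B$ seed $B$.}
\end{equation}

In the two lemmas below, $B$ has height $h$ with $2^h\ge r$, we put
$h'=\lceil h/2\rceil$, and $P\supset P_0$ is a fixed set of pins.

\begin{lem}\label{lem:spread}
Assume $|P\setminus P_0|\le(5/2)^h$, and let $U=U(P)$. If $P_0=\emptyset$ and
$P$ lies at time $0$, we also allow $U$ to be the complement of the strands
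starting in a prescribed subset of $P$. The probability that $B$ is seeded but
not excellent is at most $\exp(-3^h)$.
\end{lem}

\begin{proof}
Fix the seed $B'$, for which there are $Q^d$ choices. It is good, and we define
linked boxes from it. Call an exposed cell a \emph{witness} if it is connected.
A witness is not thin, and its test points are anchored. Every other exposed
cell is atypical. \emph{Mark} a cube if it is irregular or contains a witness.
Mark a higher box if it has at least $9$ marked children.

\emph{Step 1: it is enough to have few marks.} Suppose that
\begin{equation}\label{eq:marks}
\parbox{0.8\textwidth}{no box of height $h'$ is marked, and for $0\le i<h'$ the
proportion of marked boxes of height $i$ is at most $2^{-i}/r$.}
\end{equation}
By lemma \ref{lem:exposed}, an exposed $i$-box with $i\le g$ contains at least
$(\beta Q^d)^i$ exposed cells. So in an unmarked cube the proportion of exposed
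$i$-boxes is at most
\begin{equation}\label{eq:count}
r^{d-1/10}(\beta Q^d)^{-i}Q^{-(d+1)(g-i)}\le r^{d-1/10}(\beta Q^d)^{-g}
\le r^{-2/25}.
\end{equation}
In particular exposed cubes are marked. By lemma \ref{lem:exposed}, so are all
higher exposed boxes.

Given an unclean box, take the largest $F\subset B$ that strictly contains it
and has a bad child. Either $F=B$ or $F$ is linked, so $F$ has an exposed child.
The proportion of unclean $i$-boxes is therefore at most $Q^{d+1}$ times the sum
of the proportions of exposed boxes at levels $\ge i$. By \eqref{eq:marks} and
\eqref{eq:count}, $B$ is excellent.

\emph{Step 2: choosing cubes.} Suppose \eqref{eq:marks} fails at height
$i\le h'$. Independently of the configuration, choose $\lceil3^h/9^i\rceil$
uniform boxes of height $i$. Choose $9$ distinct children of each at random, and
continue down to cubes. This produces $m$ cubes, with $3^h\le m\le3^{h+1}$.

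We ask that all chosen boxes be marked, and that the initial ones lie in
distinct boxes of height $h'$. If $i<h'$, each initial box succeeds with
probability at least $2^{-i}/r-3^hQ^{-d(h-h')}\ge2^{-i}/(2r)$. If $i=h'$, the
single initial box succeeds with probability at least $Q^{-dh}$. Each later
choice of $9$ children succeeds with probability at least $Q^{-9d}$. The total
success probability is at least $r^{-2m}$.

So it suffices to bound by $e^{-mj/3}$ the probability that $B'$ seeds $B$ and a
\emph{fixed} such set of cubes is marked. Half of the cubes are irregular or
half contain a witness, and there are at most $2^m$ choices of the half. The
first case is covered by lemma \ref{lem:local}, because
$|U\triangle\pi(U)|\le(5/2)^h$ and $(mr^{2d})^{(5/2)^h}\le e^m$. In the second
case we fix the witnesses, at a cost of $r^{(d+1)m}$.

It remains to prove the following. Given $m'\ge m/2$ cells in distinct cubes of
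our set, the probability that $B'$ seeds $B$ and all these cells are witnesses
is at most $e^{-jm'}$.

\emph{Step 3: choosing pins.} Choose at random $j$ distinct test points in each
of the cells, and call the resulting set $S$. Note that
$|S|=jm'\ge|P\setminus P_0|$. Let $K$ consist of $J|S|$ uniform test points of
$B'$. Let $\mathcal S$ be the event that:
\begin{itemize}
\item the points of $K$ lie outside $P$, in distinct boxes of height $h'$;
\item $S$ lies on $U$ and $K$ lies off $U$;
\item $B'$ is good and all points of $S\cup K$ are anchored.
\end{itemize}
Given a configuration in the event we are bounding, $\mathcal S$ has probability
at least
\[
(\delta/2)^{|S|}(1-2\delta_0)^{J|S|}\ge(\delta/4)^{|S|}.
\]
On $\mathcal S$ the set $S\cup K$ is sparse. Indeed, a box of height $i\le h'$
contains at most $9^ij+1$ of its points, and the total is at most
$(J+1)j3^{h+1}\le j100^{h'}$.

\emph{Step 4: revealing.} Fix $S$ and $K$. By \eqref{eq:change}, we may pass to
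$\PP^{P\cup S}$ at a cost of $\Theta^{2|S|}$. Reveal the node positions and
$U(P\cup S)$, which lies in $U$. We may assume that these data are compatible
with $\mathcal S$.

Add the points of $K$ as pins, one at a time. When $x$ is added, the old
completions are exactly the new completions in which the strand from $x$ does
not end at $x$. Apply corollary \ref{cor:hit} with $X=S\cup\{x\}$ and
$X'=Y=\{x\}$. The excluded completions form a proportion at most
$1/|S|+\rho^{-1/20}\le\delta_0$. So adding $K$ multiplies the number of
completions by at most $(1-\delta_0)^{-J|S|}\le2^{|S|}$.

Now take a uniform completion for the pins $P\cup S\cup K$. For an old
completion in $\mathcal S$, every strand from $S$ lies on $U$ and ends in
$Y=S\cup(P\setminus P_0)$. Reveal $\lceil|S|/2\rceil$ strands from $S$, always
choosing the one least likely to end in $Y$. While the data remain compatible
with an old completion in $\mathcal S$, corollary \ref{cor:hit} applies with
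$X'$ the unused part of $S$ and $X=X'\cup K$. So the next strand ends in $Y$
with probability at most $2/J+2\rho^{-1/20}\le3/J$.

Altogether $\mathcal S$ has probability at most
$(2\Theta^2\sqrt{3/J})^{|S|}$. We divide by $(\delta/4)^{|S|}$, and choose $J$
so that $8\Theta^2\delta^{-1}\sqrt{3/J}\le e^{-1}$.
\end{proof}

\begin{lem}\label{lem:density}
Let $r\le k\le(5/2)^h$ and $|P\setminus P_0|\le k$. Let $K$ consist of $k$
independent uniform test points of $B$. The probability that $B$ is excellent
for $U(P)$, while $U(P\cup K)$ has density more than $\eta$ in $B$, is at most
$2e^{-\eta k/16}$.
\end{lem}

\begin{proof}
Go through $K$ in order. Retain a point if its cell is clean for $U(P)$, its
loop misses $P$ and the earlier points of $K$, and its box of height $h'$
contains no retained point. As long as the uncovered density exceeds $\eta$,
each point is retained with probability at least $\eta/2$. So, except with
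probability $e^{-\eta k/16}$, the event in the lemma yields a set $X\subset K$
of $\lceil\eta k/4\rceil$ retained points. This set is sparse and anchored, and
for the pins $P\cup X$ every strand from $X$ ends where it began.

Fix $X$, in one of at most $2^k$ ways, and pass to $\PP^{P\cup X}$. Reveal
$U(P\cup X)$ and then half of the strands from $X$. On our event everything
revealed lies in $U(P)$. By corollary \ref{cor:hit} with $X'=Y=\{x\}$, each
strand closes with conditional probability at most $2/|X|+\rho^{-1/20}$. The
total probability is at most
$2^k\Theta^{2k}(2\rho^{-1/20})^{\eta k/8}\le e^{-k}$.
\end{proof}

\section{Proof of theorem \ref{thm:long}}

We first grow an excellent set of loops from a bounded seed. It consists of
about $2^H$ loops, a small power of $n$. We then reduce this number to a
constant by repeated halving.

\begin{lem}\label{lem:all}
With high probability under $\PP$:
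\begin{enumerate}
\item some collection of at most $2^{H+2}$ cycles covers at least $(1-\eta)n$
vertices;
\item the layer is excellent for $V\setminus A$ whenever $A$ is a union of at
most $2.2^H$ arcs and $|A|\ge(1-\delta_0/4)n$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: growth from a seed.} Let $h_0=\lceil\log_2r\rceil$, and take
nested boxes $B_h$ of heights $h_0\le h\le H$. Let $P_0$ consist of the points
at time $0$ within distance $r^{3/2}$ of the base of $B_{h_0}$. Work under
$\PP^{P_0}$. Put $P_{h_0}=P_0$, and obtain $P_h$ from $P_{h-1}$ by adding $2^h$
uniform test points of $B_h$. Let $\mathcal P_h$ be the event that $B_h$ is
excellent for $U(P_h)$ and this set has density at most $\eta$ in $B_h$.

The box $B_{h_0}$ has at most $r^C$ cubes. By lemma \ref{lem:local} and
\eqref{eq:speed}, with probability at least $\frac34$ none of them is irregular
and $U(P_0)$ misses $B_{h_0}$. Then all bad cells are atypical. A bad $i$-box
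with $i\le g$ contains at least $(aQ^d)^i$ bad cells, so \eqref{eq:count} bounds
the proportion of bad $i$-boxes. In particular no cube is bad, and
$\mathcal P_{h_0}$ holds. By lemmas \ref{lem:spread} and \ref{lem:density},
\[
\PP^{P_0}(\mathcal P_{h-1}\setminus\mathcal P_h)\le\epsilon_h:=3\exp(-\eta2^h/16).
\]
So each $\mathcal P_h$ has probability at least $\frac12$. By the convention at
the end of \S\ref{sec:pin}, this remains true conditionally on all edges not
contained in the $(r^2+1)$-neighbourhood $\Lambda_h$ of the base of $B_h$.

\emph{Step 2: from $\frac12$ to $1$.} Fix $h$ and let $l$ be large. Let
$\mathcal G$ be the event that there is a set $A_*$ with the following
properties. It is the union of all loops visiting $\Lambda_h$ and of at most
$2^{H+1}$ other loops. It has at least $(1-\eta)n$ vertices. For
$U=V\setminus A_*$, the layer is seeded by a child at distance more than $r^2$
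from $\Lambda_h$.

The event $\mathcal G$ does not depend on the nodes inside $\Lambda_h$. By
\eqref{eq:half} and monotonicity, $\mathcal P_H\subset\mathcal G$. Hence
\[
\tfrac12\PP^{P_0}(\mathcal G^c)\le\PP^{P_0}(\mathcal G^c\cap\mathcal P_h)
\le\sum_{i>h}\epsilon_i.
\]
By \eqref{eq:change},
$\PP(\mathcal G^c)\le2\Theta^{|P_0|}\sum_{i>h}\epsilon_i$. This is arbitrarily
small for large $h$, since $|P_0|$ is bounded independently of $h$ and $l$. The
number of loops visiting $\Lambda_h$ is tight as $l\to\infty$. So with high
probability there is a union $A_*$ of at most $2^{H+2}$ cycles, with
$|A_*|\ge(1-\eta)n$, for whose complement the layer is seeded. This proves (1).

\emph{Step 3: removing lines one at a time.} A union of $k$ arcs is specified,
as in lemma \ref{lem:spread}, by at most $2k$ pins and a subset of them. There
are at most $(3n)^{(5/2)^H}$ specifications with at most $(5/2)^H$ pins, and
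$\log n=O(H)$. By lemma \ref{lem:spread} with $P_0=\emptyset$, with high
probability ``seeded'' implies ``excellent'' for all of them. By
\eqref{eq:speed}, we may also assume that no line moves further than $\log n$.

Given $A$ as in (2), start from $A\cup A_*$, for which the layer is seeded.
Remove the lines of $A_*\setminus A$ one at a time, always from an end of an
arc. The number of arcs stays below $3\cdot2.2^H$. If the current set gives an
excellent layer, then by \eqref{eq:half} half of the children seed it. Removing
one line affects at most $3^d$ children. So the next set gives a seeded layer,
and hence an excellent one.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:long}]
Put $X_i=\lambda_i/n$ and $f(k)=\sum X_i(1-X_i)^k$. A uniform test point of the
layer lies on a uniform line. So, given $\pi$, the density of $U(K)$ for a
sample $K$ of $k$ test points has mean $f(k)$. Its variance is at most
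$\sum X_i^2(1-X_i)^k\le1/k$, because the events of missing different cycles are
negatively correlated. By Jensen's inequality, $f(k)\le f(4k)^{1/4}$.

Let $\mathcal R$ be the event in lemma \ref{lem:all}, and let
$r\le k\le2.2^H$. Consider the event
\[
\mathcal R\cap\{f(4k)\le2\eta<f(2k)\},
\]
on which $f(k)\le\delta_0/8$. Take two independent samples $P$ and $K$ of size
$k$. With conditional probability at least $\frac12$, the density of $U(P)$ is
at most $\delta_0/4$ and that of $U(P\cup K)$ exceeds $\eta$. The first bound
makes the layer excellent for $U(P)$. By lemma \ref{lem:density}, our event has
probability at most $4e^{-\eta k/16}$.

On $\mathcal R$ we have $f(k)\le\eta+2^{H+2}/k$, which is at most $2\eta$ for
$k$ of order $2.2^H$. Summing over powers of two gives, for every fixed large
power of two $k$,
\[
\limsup_{l\to\infty}\PP(f(k)>2\eta)\le Ce^{-ck}.
\]
If $f(k)\le2\eta$, the cycles of length at most $\xi n$ contain at most
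$2\eta(1-\xi)^{-k}n$ vertices. This is at most $3\eta n$ for small $\xi$. Let
$\xi\to0$ and then $k\to\infty$.
\end{proof}

\section{The equidistribution of arcs}\label{sec:equi}

Constants may now depend on $r$ and $t$. Lemma \ref{lem:flat} controls only
lines that pass through linked cells. To reach the others we need the following
observation.

\begin{lem}\label{lem:touch}
For every $R$ and $\zeta>0$ there is $c>0$ such that the following holds with
high probability. Let $A_1,A_2$ be disjoint unions of at most $cn$ arcs, with
at least $\zeta n$ vertices of $A_1$ within distance $R$ of $A_2$. Then a line
of $A_1$ shares a node with a line of $A_2$.
\end{lem}

\begin{proof}
Partition $V$ into blocks of side about $CR/\zeta$, so that at most $\zeta n/4$
vertices are within distance $R$ of another block. Call a block \emph{idle} if,
during $[0,\kappa]$, no node lies on its boundary edges and its crossings
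multiply to the identity. For small $\kappa$, with high probability at most
$\zeta n/4$ vertices lie in blocks that are not idle.

Condition on the set of idle blocks, and on everything except their contents
during $[0,\kappa]$. This fixes $\pi$ and the weight, so these contents are
independent. In each idle block, with probability bounded below, every two lines
share a node. For fixed $A_1,A_2$, a positive proportion of all blocks are idle
and meet both sets. So the conclusion fails with probability at most $e^{-c'n}$,
with $c'$ independent of $c$. There are only $\exp(Cnc\log(1/c))$ choices of the
two sets.
\end{proof}

Fix $k$. Call $A\subset V$ \emph{large} if it is a union of at most $k$ arcs and
$|A|\ge(1-\delta_0/4)n$. Write $u(x)$ for $u((x,0)^+)$.

\begin{lem}\label{lem:mix}
For every $\zeta>0$ there are $R$ and $C_\zeta$ such that, with high
probability, every large $A$ has the following properties.
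\begin{enumerate}
\item All but $\zeta n$ vertices are within distance $R$ of $A$.
\item There is a set $E$ with $|E|\le\zeta n$ for which the following holds.
Suppose the pins are at time $0$ and the hidden segments are those of a large
set $A'\supset A$. Let $0\le u\le1$ and $\En(u)\le3$. Then $u(x)$ is within
$\zeta$ of its average over $A'$ for all but $C_\zeta$ vertices
$x\in A'\setminus E$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that lemma \ref{lem:all} applies and that there are at most $Cn$
nodes. Let $\zeta'=\zeta/10$. Choose $i\ge g$ so large that the bases of the
unclean $i$-boxes cover at most $\zeta'n/2$ vertices. Each clean $i$-box
contains a linked cell. This cell is thin, so one of its test points lies on a
line of $A$. Select one such line for each clean box.

A line passes through $r/\rho$ test points, and at most $Cn/R$ lines meet more
than $R/2$ nodes. So for large $R$, all but $\zeta'n$ vertices are within
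distance $R$ of the start of a selected line. This remains true after any $cn$
lines are discarded, for small $c$. In particular (1) holds.

Let $\ell$ be large. Cut each cycle of length at least $\ell$ into arcs of
length between $\ell$ and $2\ell$. Call those that meet at most $\ell^3$ nodes
\emph{pieces}. The others cover at most $Cn/\ell^2$ vertices. Let $A_2$ be the
union of the pieces contained in $A$ that include a selected line. Let $A_1$ be
the union of the other pieces that share no node with $A_2$. For large $\ell$,
lemma \ref{lem:touch} gives $|A_1|\le2\zeta'n$. Let $E$ consist of $A_1$ and of
the arcs that are not pieces.

Apply lemma \ref{lem:flat} with $U=V\setminus A$. The tail of the series there
is uniformly small, and each term is appreciable for only boundedly many $x$. So
$u$ is within $\zeta'$ of $\bar u$ at all but boundedly many anchored test
points on $A$. By Cauchy--Schwarz, for all but boundedly many pieces in $A'$ the
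oscillations of $u$ at their nodes and pins sum to at most $\zeta'$. A piece
shares nodes with at most $\ell^3$ others. Finally, all but $Ck\ell$ vertices of
$A'\setminus E$ lie in pieces contained in $A'$.

It follows that $|u(x)-\bar u|\le3\zeta'$ for all but boundedly many
$x\in A'\setminus E$. The average of $u$ is then close to $\bar u$, and (2)
follows after decreasing $\zeta'$.
\end{proof}

Say that neighbours $x$ and $x^*$ are \emph{matched} if the first node after
time $0$ at $x$ is also the first at $x^*$. The matching depends only on the
positions of the nodes.

Let $K$ be a set of $k$ pins at time $0$, with strands $I_1,\dotsc,I_k$ viewed
as arcs. Let $N_{ab}$ be the number of matched $x\in I_a$ with $x^*\in I_b$. Let
$\mathcal H$ be the event $|U(K)|+2\max|I_a|\le\delta_0n/10$.

\begin{lem}\label{lem:equi}
The following hold for fixed $k$, uniformly in $K$.
\begin{enumerate}
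\item There is a random $\gamma\in[0,2]$ such that, on $\mathcal H$ and for all
$a\ne b$, $N_{ab}=\gamma|I_a||I_b|/n+o(n)$ in probability.
\item Fix $R$. Let $M$ count the vertices $y$ that lie between $\ell$ and
$\xi n$ steps after some $x$ on the same strand, with $|x-y|\le R$. Then
$\limsup_l\EE(M;\mathcal H)/n\to0$ as $\ell\to\infty$ and $\xi\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:change} we may work under $\PP^K$. Reveal the node positions and
$U(K)$, and for (1) reveal also $I_b$. Let $A_0$ be the set of hidden lines. All
expectations below are restricted to the event $|A_0|\ge(1-\delta_0/8)n$, which
contains $\mathcal H$.

Reveal $I_a=\{x_0,x_1,\dotsc\}$ one line at a time. Let $\mathcal F_s$ be the
information after $s$ steps, and $A_s$ the set of lines still hidden. Both stay
constant after the strand ends, and $A_\infty=A_0\setminus I_a$. Put
$\tau=\lfloor\delta_0n/8\rfloor$, so that $A_\tau$ is large.

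Let $u_s(y)$ be the conditional probability, given $\mathcal F_s$, that
$y\in I_a\cap A_s$. Let $v_s$ be its average over $A_s$. The end of the revealed
part may be regarded as an extra pin without changing the completions. So by
lemma \ref{lem:pin}, with time reversed, $u_s$ has energy at most $3$. Lemma
\ref{lem:mix} therefore applies with $A=A_\tau$ and $A'=A_s$. In particular,
uniformly in $s\le\tau$,
\begin{equation}\label{eq:L1}
\EE\sum_{y\in A_s}|u_s(y)-v_s|=o(n).
\end{equation}

(1) Let $\phi(y)$ indicate that $y$ is matched to a vertex of $I_b$. Let
$\phi_s$ be its average over $A_s$, so that $|\phi_{s+1}-\phi_s|\le C/n$. We
have
\[
\EE\Big(\sum_{y\in A_\infty}\phi(y)-|A_\infty|\phi_s\Bigm|\mathcal F_s\Big)
=-\sum_{y\in A_s}(\phi(y)-\phi_s)(u_s(y)-v_s).
\]
Use this at times $s$ and $\tau$ and subtract. By \eqref{eq:L1},
$\EE(|A_\infty|(\phi_\tau-\phi_s)\mid\mathcal F_s)$ is $o(n)$ in $L^1$,
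uniformly in $s\le\tau$. Now multiply the identity
\[
(\phi_\tau-\phi_0)^2=2\sum_{s=1}^\tau(\phi_s-\phi_{s-1})(\phi_\tau-\phi_s)
+\sum_{s=1}^\tau(\phi_s-\phi_{s-1})^2
\]
by $|A_\infty|$ and take expectations. We get
$\EE\,|A_\infty|(\phi_\tau-\phi_0)^2=o(n)$.

On $\mathcal H$ we have $A_\tau=A_\infty$, so $N_{ab}=\gamma_b|I_a|+o(n)$. Here
$\gamma_b=\phi_0$ does not depend on $a$, and $\gamma_b\le2|I_b|/n$. Since
$N_{ab}=N_{ba}$, we get $\gamma_b|I_a|=\gamma_a|I_b|+o(n)$. Summing over $a$
proves (1) with $\gamma=n\sum\gamma_a/\sum|I_a|$.

(2) For $s\le\delta_0n/10$ put $s'=s+\lceil\xi n\rceil$, which is at most $\tau$
for small $\xi$. Let $\Gamma_s$ be the set of $y\in A_s$ within distance $R$ of
one of $x_{s-\ell},\dotsc,x_{s-1}$, and let $Z_s=|\Gamma_s\setminus A_{s'}|$. On
$\mathcal H$, each vertex of $I_a$ counted by $M$ is counted by at least $\ell$
of the $Z_s$. By the definition of $u_s$,
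\[
\EE Z_s=\EE\sum_{y\in\Gamma_s}u_s(y)-\EE\sum_{y\in\Gamma_s\cap A_{s'}}u_{s'}(y).
\]
Replace $u_s$ and $u_{s'}$ by their averages, using lemma \ref{lem:mix}. This
gives
\[
\EE(1-v_{s'})Z_s\le\EE(v_s-v_{s'})|\Gamma_s|
+2\EE\big(\zeta|\Gamma_s|+|\Gamma_s\cap E|+C_\zeta\big)+o(1).
\]

The quantity $v_s|A_s|$ is the conditional expectation of the remaining length
of the strand. Hence $\EE(v_s-v_{s'}\mid\mathcal F_s)\le3\xi$ and
$1-v_{s'}\ge\EE(|A_\infty|\mid\mathcal F_{s'})/n$. So the left-hand side is at
least $\frac12\EE(Z_s;\mathcal H)$. Also $|\Gamma_s|\le C_R\ell$, and each
vertex lies in at most $C_R\ell$ of the sets $\Gamma_s$. Summing over $s$ and
$a$ gives
\[
\limsup_l\EE(M;\mathcal H)/n\le kC_R(\xi+\zeta+C_\zeta/\ell).
\]
Since $\zeta$ is arbitrary, (2) follows.
\end{proof}

\section{Proof of theorem \ref{thm:PD}}

Take $K$ to be a uniform set of $k$ vertices, independent of the process. Let
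$l\to\infty$ and then $k\to\infty$. With probability tending to one, every
strand has length $o(n)$ and every cycle longer than a fixed multiple of $n$
meets $K$. By theorem \ref{thm:long} with $\varepsilon=3\eta$, also
$\PP(\mathcal H)\to1$.

\begin{proof}[Proof of (1)]
Fix $\zeta>0$. By theorem \ref{thm:long}, lemma \ref{lem:mix}(1) and translation
invariance, there are $\xi'$, $R$ and $\kappa$ such that the following two
things hold with probability at least $1-\zeta$ for large $l$. Some $y$ within
distance $R$ of the origin lies in a cycle longer than $\xi'n$. No node touches
this ball before time $\kappa$.

Suppose also that the cycle of the origin has length $s\in(\ell,\xi n]$, where
$\xi<\xi'$. Insert into the empty region a bounded sequence of crossings whose
product is the transposition $(0\,y)$. For each $y$ this is an injective
modification, and it reduces probabilities by at most a factor independent of
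$\ell$, $\xi$ and $l$. Afterwards $0=\pi^s(y)$, and their common cycle is longer
than $\xi'n$.

A pin falls between $y$ and $0$ with probability at most $k\xi$. Choose $k$
large, and then apply lemma \ref{lem:equi}(2) and translation invariance. The
limiting probability of the new event tends to $0$ as $\ell\to\infty$ and
$\xi\to0$. So the limit in (1) is at most $\zeta$.
\end{proof}

\begin{proof}[Proof of (2)]
Flipping the node that matches $x$ is an involution. It preserves the unweighted
law and the matching, and replaces $\pi$ by $\pi\circ(x\,x^*)$. It either splits
a cycle and multiplies the weight by $\theta$, or does the reverse.

Let $\mu n$ be the number of vertices in cycles longer than $\xi n$. Let $\nu n$
be the number of matched $x$ such that $x$ and $x^*$ both lie in such cycles and
are not within $\xi n$ steps of each other. A flip changes $\mu$ and $\nu$ by at
most $C\xi$.

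We first bound $\nu$ from below. Given everything else, an edge has probability
bounded below of being the only edge at its endpoints with a node in $[0,1]$.
So with high probability at least $c_0n$ vertices are matched, where
$c_0=c_0(d,\theta)$. We may assume $\eta\le c_0/(100\Theta)$.

If $\nu\le c_0/4$ and $\mu\ge1-3\eta$, then at least $c_0n/2$ matched vertices
$x$ are within $\xi n$ steps of $x^*$. Flipping at such an $x$ puts $x$ or $x^*$
in a cycle of length at most $\xi n$. Counting flips, we get for $y\le c_0/4$
\[
\tfrac12c_0\,\PP(\nu\le y)\le6\Theta\eta\,\PP(\nu\le y+C\xi)+o(1),
\]
where the error is uniform in $y$, and vanishes as $l\to\infty$ and then
$\xi\to0$. Since $12\Theta\eta/c_0\le\frac12$, iteration gives
$\PP(\nu\le c_0/8)=o(1)$.

Let $X$ be a subsequential limit of $(\lambda_i/n)$ in the product topology. We
claim that, for every nonnegative measurable $F$,
\begin{equation}\label{eq:balance}
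\EE\sum_{i\ne i'}X_iX_{i'}F(X_i,X_{i'},X\setminus\{X_i,X_{i'}\})
=\theta\,\EE\sum_iX_i\int_0^{X_i}F(y,X_i-y,X\setminus\{X_i\})\,dy.
\end{equation}
It suffices to take $F$ continuous, and zero when either of its first two
arguments is small.

For a matched $x$, evaluate $F$ in whichever of the original and flipped
configurations has $x$ and $x^*$ in different cycles. Its arguments are the
lengths of these two cycles and the list of the other lengths, all divided by
$n$. Let $n\Sigma_1$ be the sum of these values over those $x$ whose cycle in
$\pi$ misses $x^*$. Let $n\Sigma_2$ be the sum over the other matched $x$. Put
$G=\mu^2/\max(\nu,c_0/8)$. Since a flip changes $G$ by $O(\xi)$,
\[
\EE\,G\Sigma_1=\theta\,\EE\,G\Sigma_2+O(\xi).
\]

Group the terms of $\Sigma_1$, $\Sigma_2$ and $\nu$ by the strands containing
$x$ and $x^*$, and apply lemma \ref{lem:equi}(1). For large $k$ the strands are
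short. So pairs on a single strand do not contribute, and $F$ is nearly constant
on each group. Up to errors which vanish in probability as $l\to\infty$ and then
$k\to\infty$, the sums $\Sigma_1$ and $\Sigma_2$ equal $\gamma$ times the two
sums in \eqref{eq:balance}, evaluated at $(\lambda_i/n)$. In the same sense
$\nu=\gamma\mu^2+O(\xi)$. Hence $\gamma G=1+O(\xi)$ when $\nu>c_0/8$. Letting
$\xi\to0$ proves \eqref{eq:balance}.

Put $|X|=\sum X_i$, which is at least $1-3\eta$, and $Y=X/|X|$. For a bounded
function $\psi\ge0$ define
\[
p(n_1,\dotsc,n_q)=\EE\Big(\psi(|X|)
\sum_{i_1,\dotsc,i_q\text{ distinct}}Y_{i_1}^{n_1}\dotsm Y_{i_q}^{n_q}\Big).
\]
In \eqref{eq:balance} take
\[
F(y,z,X')=\psi(|X|)\,|X|^{-\sum n_a}\,y^{n_1-1}z^{n_2-1}
\sum_{i_3,\dotsc,i_q\text{ distinct}}\prod_{a\ge3}(X'_{i_a})^{n_a},
\]
where $|X|=y+z+|X'|$. The Beta integral gives
\[
p(n_1,n_2,\dotsc,n_q)=\theta\,\frac{(n_1-1)!\,(n_2-1)!}{(n_1+n_2-1)!}\,
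p(n_1+n_2,n_3,\dotsc,n_q).
\]
So for fixed $\sum n_a$, the quantity $p$ is proportional to
$\theta^q\prod(n_a-1)!$. Thus, given $|X|$, the partition generated by
independent samples from $Y$ obeys Ewens' sampling formula. This characterises
$\PD(\theta)$, see \cite[chapters 2 and 3]{Pi}. Finally, by (1), $N/n$ converges
to $|X|$ jointly with the cycle lengths along our subsequence.
\end{proof}

\begin{proof}[Proof of corollaries \ref{cor:one} and \ref{cor:two}]
Let $\theta=1$ and fix $\ell$. By \eqref{eq:speed}, the event that a vertex lies
in a cycle of length at most $\ell$ is approximated by local events, uniformly
in $l$. So the proportion of such vertices converges in probability to the
probability of this event on $\ZZ^d$. Theorem \ref{thm:long} gives
$p(t)\ge1-\varepsilon$, and ergodicity gives an infinite cycle almost surely. By
theorem \ref{thm:PD}(1), $N/n\to p(t)$, and we apply theorem \ref{thm:PD}(2).

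For $\theta=2$, the function $\sum X_i^2$ is bounded and continuous on ranked
sequences of sum at most $1$, and its mean under $\PD(2)$ is $\frac13$. The
claims follow from theorems \ref{thm:PD}(2) and \ref{thm:long}.
\end{proof}

\appendix
\section{Independent obstacles}

We prove lemma \ref{lem:iid}. At every fixed time, the positions of $U$ form a
Bernoulli set independent of the nodes. If $p\ge2\delta$, a given cell is thin
with probability at most $e^{-c\rho^d}$. So assume $p<2\delta$. Conditions (a)
and (b) fail with probability at most $e^{-cj}$. A union bound over $r^C$ choices
is harmless, so we need only prove (c) for fixed $x,y,y',s$.

Divide space into blocks of side $T^2$. Call a block \emph{open} if, within
distance $T^2$ of it:
\begin{itemize}
\item there is no line of $U$ at time $s+w$;
\item every edge has a node during $[s+w,s+w+T]$;
\item no forward path meets $T^2$ nodes during this interval.
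\end{itemize}
All lines that visit a cluster of open blocks during this interval lie outside
$U$. They are joined to each other through nodes, because successive occupants
of a vertex share a node and every edge carries one.

Openness has bounded range of dependence on the block lattice. Its probability
is as close to $1$ as we like, if $T$ is large and then $\delta$ is small. By
\cite{LSS}, the open blocks contain a Bernoulli site percolation with parameter
close to $1$, which we may take independent of the nodes before time $s+w$. We
use two standard facts about such a percolation, see \cite{PP}. A given block is
joined to distance $j$ with probability at least $\frac12$. Except with
probability $e^{-cj}$, all open paths of diameter at least $j$ in the box of
radius $w^2/2$ around $x$ are joined inside this box.

Consider the line through $(y,s)$. Except with probability $e^{-cj}$, it meets
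at least $w$ nodes during $[s,s+w]$. The difference of two lines is a simple
random walk away from the origin, and is transient. So the number of nodes they
share has an exponential tail. Hence, except with probability $e^{-cj}$, our line
meets at least $w/j$ distinct lines. By \eqref{eq:speed} we may assume that all
of them stay within distance $w^{3/2}$ of $x$.

At time $s+w$ these lines occupy $j$ blocks at mutual distance at least $3j$,
since $w/j\gg j^{d+1}$. Except with probability $2^{-j}$, one of these blocks is
joined to distance $j$. The same holds for the line through $(y',s)$, and the
two open paths are joined. This gives the route in (c). It can be taken to pass
at most $w^{3d}$ nodes, since except with probability $e^{-cj}$ the whole region
contains fewer than that.\qed

\end{document}
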